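# Strictly Δ-modular integer programs are solvable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An integer matrix of full column rank is *strictly Δ-modular* if all its maximal minors lie in {0, ±Δ}. We prove that, for every fixed Δ, integer programs with such constraint matrices can be solved in deterministic polynomial time. This settles a conjecture of Nägele, Nöbel, Santiago and Zenklusen. Previously, optimization was known only for Δ ≤ 2, and feasibility only for Δ ≤ 4, using randomization. We also minimize submodular functions under congruence constraints of any fixed modulus, answering a question of Nägele, Sudakov and Zenklusen.

## 1. Introduction

A central conjecture in integer programming states that min{cᵀx : Ax ≤ b, x ∈ ℤⁿ} is solvable in polynomial time when A has rank n and its n×n minors are bounded in absolute value by a constant Δ. Artmann, Weismantel and Zenklusen [AWZ] proved it for Δ = 2. Fiorini, Joret, Weltge and Yuditsky [FJWY] handled matrices with bounded subdeterminants and two nonzeros per row or per column. Related structured classes are treated in [A+, K].

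The strictly Δ-modular case makes no assumption on the shape of A, and for Δ = 2 it is equivalent to the full conjecture [AWZ]. It is stated as Conjecture 2 in [NNSZ]. For Δ > 2, the best results were randomized algorithms for feasibility when Δ = 3 [NSaZ] and Δ = 4 [NNSZ].

**Theorem 1.** For every fixed Δ, strictly Δ-modular integer programs can be solved in deterministic polynomial time.

Let H be a nonsingular n×n submatrix of A. Then AH⁻¹ is totally unimodular (TU), and ℤⁿ/Hℤⁿ has order Δ. So, as in [NNSZ], Theorem 1 follows from the next theorem.

**Theorem 2.** Fix a finite abelian group Γ. Given a TU matrix T, integer vectors b and c, a homomorphism γ: ℤⁿ → Γ and r ∈ Γ, one can solve

min{cᵀx : Tx ≤ b, γ(x) = r, x ∈ ℤⁿ}

in deterministic polynomial time.

Theorem 2 is new even for network matrices. For example, it finds a minimum-weight bipartite perfect matching with r mod m red edges, for fixed m and weights given in binary. The earlier algorithms for general m are randomized and need unary weights (see [NSaZ]). The recent preprint [Du] on exact matching would cover the unweighted case.

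**Theorem 3.** Fix Γ. Given a value oracle for a submodular function f on the subsets of U, labels γ: U → Γ and r ∈ Γ, one can minimize f(S) subject to γ(S) = r in polynomial time.

This was known for prime-power moduli, and the general case was left open in [NSuZ]. For other moduli, the related Horn-SAT problem has no polynomial algorithm under the Exponential Time Hypothesis [BGG].

The exponent in Theorems 1 and 2 is enormous. The conjecture for matrices with several different nonzero absolute values of maximal minors remains open.

**Outline.** Section 2 proves Theorem 3. Section 3 uses Seymour's decomposition to reduce Theorem 2 to graphic and cographic nodes with subproblems attached. Section 4 treats cographic nodes. Section 5 proves a zero-sum theorem for directed cycles, which Section 6 uses to treat graphic nodes.

**Conventions.** We put m = |Γ|, and O(1) denotes a bound depending only on m. Values of γ are called *residues*. We often use that any m elements of Γ contain a nonempty subfamily with sum zero.

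## 2. Submodular functions

**Theorem 4.** Let 𝓛 be a family of subsets of a finite set U that contains ∅ and is closed under union and intersection. Let F: 𝓛 → ℝ be supermodular with F(∅) = 0, and let γ: U → Γ. Suppose that γ(R) ≠ 0 whenever F(R) > 0. Then some O(1) elements meet every R with F(R) > 0.

*Proof.* We use induction on m. The case m = 1 is trivial.

For A ⊆ U, let g(A) = max{F(R) : R ∩ A = ∅} ≥ 0, and let Q_A be the largest maximizer. By supermodularity, A ⊆ B implies Q_B ⊆ Q_A. We seek a set A of size O(1) with g(A) = 0.

For Y ⊆ Q in 𝓛 and v ∈ Q∖Y, let T_v be the largest maximizer of F subject to Y ⊆ T ⊆ Q−v. If u ∈ Q∖T_v, then F(T_u ∩ T_v) ≤ F(T_v). Hence F(T_u ∪ T_v) ≥ F(T_u), and so T_v ⊆ T_u. The sets ↓v = Q∖T_v are therefore the principal down-sets of a preorder on Q∖Y. Its equivalence classes are called *classes*.

In Steps 1 and 2 we take Y = ∅ and Q = Q_A, so that T_v = Q_{A+v}. Since F ≤ g(A) on subsets of Q, the deficit g(A) − F is subadditive under intersections of such subsets.

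*Step 1. If g(A) > 0, then g(A+v) ≤ (1 − 1/m)g(A) for some v.*

Starting from Q, repeatedly delete zero-sum families of maximal classes. This gives a down-set I with γ(I) = γ(Q) that is generated by fewer than m elements v_i. The set Q∖I = ⋂T_{v_i} has residue zero, so its deficit is at least g(A). Thus some T_{v_i} has deficit at least g(A)/m.

Let n be 2m times the number of maximal subgroups of Γ. A *system* consists of disjoint sets Z, X_1, …, X_n such that Z and all Z ∪ X_j belong to 𝓛. In addition, each maximal subgroup M is assigned 2m indices j of its own, and these satisfy γ(X_j) ∉ M. The *cost* of the system is the maximum of the numbers −F(Z), −F(Z ∪ X_j), and F(W) for W ∈ 𝓛 with W ⊆ Z ∪ ⋃X_j.

*Step 2. For every A, either there is a system of cost at most (n+m)g(A), or adding O(1) elements to A makes g zero.*

Call M *needy* while fewer than 2m classes are assigned to it. Consider the classes that are not below or equal to a chosen class and whose residue lies outside some needy M. Choose a maximal one, assign it to such an M, and repeat. The chosen classes form an antichain.

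Suppose the process stops while some M is needy. Then every class outside the down-set of the chosen classes has residue in M. Apply induction to the members of 𝓛 that are unions of these classes, treating each class as one element. Let B consist of A together with representatives of the chosen classes and of the classes given by induction. If u ∈ Q∖Q_B, then Q_B = Q_{B+u} ⊆ T_u. So Q_B is one of the unions considered, and it avoids the hitting set. Hence g(B) = 0.

Otherwise we obtain classes [v_1], …, [v_n]. Put I = ⋃↓v_j. From I∖[v_j], repeatedly delete zero-sum families of maximal classes lying outside ⋃_{i≠j}↓v_i. We reach a down-set I_j with fewer than n+m generators. The sets X_j = I∖I_j are disjoint, and γ(X_j) = γ([v_j]). With Z = Q∖I, subadditivity of the deficit gives the cost bound.

*Step 3. Given a system of cost θ, there is a set A of n elements with g(A) ≤ (2n+2)θ.*

Fix X = X_j, assigned to M. Consider only sets W ⊆ X with Z ∪ W ∈ 𝓛, and put k(W) = θ − F(Z ∪ W). This function is nonnegative and submodular, and k(X) ≤ 2θ. Call W *bad* if γ(W′∖W) ∈ M for every W′ ⊇ W with k(W′) ≤ 2k(W) + 2θ. The choice W′ = X is allowed, so all these W′ satisfy γ(W′) ≡ γ(X) mod M.

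We claim that some z_j ∈ X lies in every bad set. List the bad sets W_1, W_2, … by increasing k, and put P_t = X ∩ W_1 ∩ … ∩ W_t. We show by induction that γ(P_t) ≡ γ(X) mod M.

Let Y = W_t ∪ P_{t−1}, and form the preorder for Y ⊆ X by minimizing k. Each v ∈ X∖Y is avoided by some W_s ∪ W_t ⊇ Y with s < t. Hence k(T_v) ≤ 2k(W_t), and so γ(↓v) ∈ M. As this holds for every v, all classes have residue in M. Thus γ(Y) ≡ γ(X), and

γ(P_t) = γ(P_{t−1}) + γ(W_t) − γ(Y) ≡ γ(X).

Since γ(X) ∉ M, the last P_t is nonempty. This proves the claim.

Now let R ∈ 𝓛 avoid A = {z_1, …, z_n}. Then F(R ∪ Z) ≥ F(R) − 2θ. No set R_j = R ∩ X_j is bad, so we may choose witnesses R_j′ ⊇ R_j. By supermodularity, enlarging R_j to W changes F by at least k(R_j) − k(W), whatever has been done in the other X_i.

For each M, enlarge R_j to X_j for the m indices with largest k(R_j). Each gains at least k(R_j) − 2θ. For each of the other m indices, keep the option of enlarging R_j to R_j′, which loses at most k(R_j) + 2θ. Every resulting set has value at least F(R) − (2n+2)θ.

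The options include m residues outside each maximal subgroup, so their subset sums cover Γ. Indeed, a nonempty proper subset of Γ has a proper stabilizer, and an unused option outside the stabilizer enlarges the set of sums. Hence some resulting set has residue zero, and F(R) ≤ (2n+2)θ.

*Conclusion.* If no system exists, apply Step 2 with A = ∅. Otherwise take a system of minimum cost θ and apply Step 3. If θ = 0 we are done. If θ > 0, then O(1) applications of Step 1 give g(A) < θ/(n+m). The second alternative of Step 2 must then hold. ∎

*Proof of Theorem 3.* We use the algorithm of [NSuZ]. Let S\* be optimal for f′(S) = f(S) + ε|S|, with ε > 0 small. Apply Theorem 4 to R ↦ f′(S\*) − f′(S\*∖R) on subsets of S\*, and to R ↦ f′(S\*) − f′(S\* ∪ R) on subsets of U∖S\*. Let A and B be the two hitting sets. For A ⊆ S ⊆ U∖B,

f′(S) ≥ f′(S ∩ S\*) + f′(S ∪ S\*) − f′(S\*) ≥ f′(S\*).

So S\* is the smallest minimizer of f in this interval. It suffices to try all A and B of size O(1). ∎

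## 3. Reduction to a single node

A lattice L ⊆ ℤ^E is *regular* if it is the integer kernel of a TU matrix. Equivalently, every y ∈ L is a *conformal* sum of {0,±1}-vectors of L, meaning that no cancellation occurs in any coordinate.

Add slack variables and solve the linear relaxation of Theorem 2. If it is infeasible, we stop. If it is unbounded, it suffices to solve the problem with c = 0, since m times an integral ray preserves residues. Otherwise, translate an integral optimum to 0. We must now minimize c(y) over the vectors y of a regular lattice L that lie in an integral box and have a prescribed residue.

### 3.1 The decomposition

We use Seymour's theorem [S] in the following form, due to Dinitz and Kortsarz [DK] (see also [FGLS, §3]).

> For a regular matroid one can find in polynomial time a tree of matroids with these properties. Each node is graphic, cographic, or obtained from R₁₀ by deleting elements and adding parallel ones. Only adjacent nodes share elements, and they share nothing, one element, or a triangle of both. The cycles of the matroid are the symmetric differences of cycles of the nodes that agree on shared elements.

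We may assume that in a cographic node every shared triangle is the edge cut around a single vertex (compare [AF]). To arrange this, represent the simplification of the node by a 3-edge-connected graph G. Parallel elements correspond to subdividing edges, in any order. Triangles correspond to 3-edge cuts, and these do not cross.

If a shared triangle is a cut with at least two vertices on each side, split the node into two by contracting either side. Join the two new nodes along a new triangle parallel to the cut. Every old shared set fits in one of them, and fewer than |V(G)| splits are needed in total. Next, if several shared triangles lie on the same cut, move them to a new graphic node (a triangle with parallel edges) attached along a single new triangle. Finally, order each subdivided edge so that the remaining triangles are adjacent to their vertices.

Represent each node by a regular lattice, using circulations for graphic nodes and potential differences for cographic nodes. Choose signs so that both lattices contain the all-one vector **1** of each shared triangle T = {1,2,3}.

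The *pattern* of y is y|_T modulo **1**. Every pattern can be written αe_i − βe_j with i ≠ j and α, β ≥ 0. Its *units* are α copies of e_i and β copies of −e_j. These are exactly the nonzero patterns of the level sets {k ∈ T : y_k ≥ ℓ}, ℓ ∈ ℤ. A single shared element with value t is given pattern te_1, and an empty shared set has pattern 0.

**Lemma 5.** Let L be regular with **1** ∈ L. Every y ∈ L with y_3 = 0 is a conformal sum of {0,±1}-vectors of L with third coordinate zero, whose nonzero patterns are exactly the units of the pattern of y.

*Proof.* Subtract a multiple of **1** so that, up to order, y|_T = (α,0,−β). Decompose conformally.

If a summand equals (1,0,−1) on T, add **1** and decompose it again. The new pieces have disjoint supports outside T. They can therefore be grouped into two {0,±1}-vectors, equal to (1,0,0) and (1,1,0) on T.

Now all nonzero patterns are the required units. Add multiples of **1** to make the third coordinates zero. On T, the summands become the signed level sets of y, so the sum is conformal there too. ∎

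Glue the node lattices by requiring equal values on shared elements and value zero on the third element of each shared triangle. Keep the shared elements as coordinates. Matching the summands from Lemma 5 shows that each gluing preserves regularity.

Modulo 2, each gluing gives the matroid sum. Indeed, after adding the triangle, two agreeing cycles use at most one shared element, so they can be signed consistently. A regular matroid determines its regular lattice up to coordinate signs, which can be computed in polynomial time (Camion's theorem). So we may assume that the glued lattice projects onto L.

Give the new coordinates cost and residue zero. Any solution is a conformal sum of {0,±1}-vectors. These have nonnegative cost, because 0 is optimal for the relaxation. Deleting zero-sum subfamilies leaves fewer than m of them, so we may restrict every coordinate to [−m,m]. We then perturb c lexicographically, so that distinct integer points of the box have distinct costs.

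### 3.2 The node problem

Root the tree. The *table* of a subtree lists its cheapest vector in the box for each residue and each pattern on the set shared with its parent. A table has O(1) entries. We compute the tables bottom-up.

At a node, partition the coordinates of its subtree into *blocks* τ. Each child subtree, including the elements it shares with the node, is a block. Each remaining element of the node is a singleton block. Every block has a regular lattice L_τ, patterns satisfying Lemma 5, and a known table. From now on, L denotes the lattice of the node's subtree.

To compute one table entry, fix the elements shared with the parent by shrinking their bounds. Assume the entry exists and call it Y. By optimality, each restriction Y_τ is a table entry of τ.

An R₁₀-type node imposes at most five equations with coefficients in {0,±1}. Dynamic programming over partial sums and residues solves it. It remains to find Y at cographic and graphic nodes.

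A *move* is a nonzero {0,±1}-vector of some L_τ whose pattern is zero or a unit. A move with pattern zero is a *loop*. A move is *available at y* if adding it to y stays in the box.

For each σ ∈ Γ, *reserve* the m blocks that have the cheapest loops of residue σ available at Y. If fewer than m blocks have such a loop, reserve all of them. The next lemma remains true if further blocks are reserved.

**Lemma 6 (repair).** In unreserved blocks, loops available at Y have nonnegative cost. Moreover, let g ∈ L be a sum of moves in unreserved blocks, each available at Y. If γ(g) = 0 and every g_τ has zero or unit pattern, then c(g) ≥ 0.

The point is that Y + g need not lie in the box.

*Proof.* A negative loop in an unreserved block yields m negative loops of the same residue in distinct blocks. Adding them all would improve Y.

By Lemma 5, g_τ is a conformal sum of loops and at most one other move. Each summand is available at Y, because each of its nonzero entries occurs with the same sign in an available move. Delete zero-sum families of loops until fewer than m loops remain in total. Replace these by loops of the same residues and no greater cost, in distinct reserved blocks. Adding the result to Y gives a solution of cost at most c(Y) + c(g). ∎

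## 4. Cographic nodes

Contract the third edge of each triangle shared with a child. Each block now has three *terminals* v_1, v_2, v_3 in the vertex set V, not necessarily distinct. After negating patterns where necessary, y ∈ L if and only if y_τ ∈ L_τ for all τ and there is x ∈ ℤ^V such that each y_τ has pattern (x_{v_1}, x_{v_2}, x_{v_3}). Let x\* be such a potential for Y, with entries of absolute value O(|V|).

A *step on R ⊆ V* is a vector of L with potential 1_R or −1_R that consists of at most one move per block. These moves must be non-loops, lie in unreserved blocks, and be available at Y.

**Claim.** There is a set A of O(1) vertices such that every step on a set disjoint from A has nonnegative cost.

*Proof.* By symmetry, consider potentials 1_R. We use a version of the three-terminal gadget of [AWZ].

In each unreserved block, let g_i^± be a cheapest available move with pattern ±e_i. Introduce 0/1 variables ξ_v for v ∈ V, required to vanish at the terminals of reserved blocks. For each unreserved block, introduce four more 0/1 variables s_0, …, s_3 and put

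λ_i^+ = ξ_{v_i} − s_i, λ_i^− = s_0 − s_i, g_τ = Σ_i (λ_i^+ g_i^+ + λ_i^− g_i^−).

Require λ_i^± ≥ 0, with equality if g_i^± does not exist.

The feasible assignments, viewed as sets, are closed under union and intersection. The pattern of g_τ is (ξ_{v_1}, ξ_{v_2}, ξ_{v_3}), and both c(g) and γ(g) are linear in the variables. By Lemma 6, Theorem 4 applies to F = −c(g). In the resulting hitting set, replace each auxiliary variable by the terminals of its block. Add the terminals of the reserved blocks to obtain A.

A step on R disjoint from A is represented, at no greater cost, by ξ = 1_R. In a block with at most one terminal in R, set all s_i = 0. In the other blocks, set s_0 = 1 and s_i = ξ_{v_i}. This assignment avoids the hitting set, so its cost is nonnegative. ∎

Guess A, the values of x\* on A, the reserved blocks and their table entries. There are polynomially many guesses. Fix these values and solve the linear program in (y,x), without the residue constraint.

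For the correct guess, consider a rational feasible direction at Y, scaled to be integral. By Lemma 5, applied to the level sets of its potential, it is a conformal sum of steps avoiding A and available loops in unreserved blocks. Each nonzero summand has nonnegative cost, and hence positive cost by the perturbation. So Y is the unique optimum. The cheapest integral solution of the right residue, over all guesses, is therefore Y.

## 5. A zero-sum theorem for directed cycles

In this section, digraphs have arc labels in Γ. Paths and cycles are directed, and "disjoint" means vertex-disjoint. We may *switch* labels by adding φ(v) − φ(u) to each arc uv, for any φ: V → Γ. This preserves the residues of cycles.

**Proposition 7.** There is ε = ε(m) > 0 with the following property. Let ω ≥ 0 be arc weights. Let 𝒞 be a nonempty finite family of pairwise intersecting cycles, repetitions allowed, such that each vertex lies on at most ε|𝒞| of them. Then, for some nonempty subfamily 𝒞′, the union of 𝒞′ contains disjoint cycles with total residue zero and total weight at least ½·max{ω(C) : C ∈ 𝒞′}.

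We first prove an algebraic lemma. An *S–T linkage*, where |S| = |T|, is a disjoint union of |S| paths from S to T and any number of cycles. Put q = 2m²(m+1).

**Lemma 8.** Let m > 1. Let S, A be disjoint sets of sources and T, B disjoint sets of sinks, with all four sets disjoint and |S| = |T| ≤ m. Let Σ ≠ ∅ be the set of residues of S–T linkages. Let Σ⁺ be the set of residues of (S+a)–(T+b) linkages, over all a ∈ A and b ∈ B.

Suppose that, for every coset of a proper subgroup, no q vertices meet all A–B walks with residue outside that coset. Then |Σ⁺| ≥ min(m, |Σ|+1).

*Proof.* Let K = ℂ(x_e : e an arc), and work in the group algebra K[Γ]. Give each arc e the weight x_e[γ(e)]. Let M be the weighted adjacency matrix and G = (I−M)⁻¹. By Jacobi's minor identity (see [T]),

Φ := det(I−M)·det G[S,T] = Σ_P ± x^P [γ(P)],

where P ranges over the S–T linkages. Define Φ_{ab} in the same way for S+a and T+b.

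The partial derivatives of Φ of all orders span, over K, the same space 𝒱 as its coefficients, namely span{[σ] : σ ∈ Σ}. The span of the derivatives of order at most j grows strictly with j until it equals 𝒱. So 𝒱 is spanned by at most m derivatives of order less than m. These involve a set E_0 of at most m² arcs.

Let 𝒰 consist of the u ∈ K^A for which uᵀG vanishes on T and on the tails of E_0. It has codimension at most q/2. For u ∈ 𝒰, changing the weights of the arcs in E_0 leaves uᵀG unchanged. Hence the block-triangular identity

Σ_a u_a Φ_{ab} = ±(uᵀG)_b Φ

holds for all values of those weights, with u and (uᵀG)_b held fixed. Differentiating gives (uᵀG)_b·𝒱 ⊆ span{[σ] : σ ∈ Σ⁺}.

Thus Ω + Σ ⊆ Σ⁺, where Ω is the union of the supports of the elements (uᵀG)_b with u ∈ 𝒰 and b ∈ B. If Ω lies in no coset of a proper subgroup, then Σ + Ω = Γ or |Σ + Ω| > |Σ|, and we are done.

Otherwise, some nontrivial character χ takes a constant value λ ∈ χ(Γ) on Ω. Let G^χ and G^1 be the images of G under χ and under the trivial character. Then N = (G^χ − λG^1)[A,B] has rank at most q/2. For u in the left kernel of N and w in its right kernel, define the linear forms

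p_v = (uᵀG^1)_v, p′_v = (uᵀG^χ)_v, r_v = (G^1w)_v, r′_v = (G^χw)_v.

Differentiating uᵀNw = 0 gives uᵀ(∂N/∂x_e)w = 0. For an arc e from i to j, this says

χ(γ(e)) p′_i r′_j = λ p_i r_j. (1)

Multiplying by x_e and summing over the arcs entering j ∉ A gives

p′_j r′_j = λ p_j r_j. (2)

The columns of G^1[A,·] for which p_v is the zero form span a space of dimension at most q/2. Disjoint paths give nonzero minors of G^1. So, by Menger's theorem, at most q/2 vertices meet all paths from A to such vertices v. Similarly, at most q/2 vertices meet all paths from {v : r_v = 0} to B.

Follow an A–B walk that avoids both sets. At its first vertex, p′ = p. By (1), (2) and induction, at each later vertex we have p′ = θp and r′ = λθ⁻¹r, where θ is χ of the residue so far. At the last vertex r′ = r, so θ = λ. All these walks therefore have residues in one coset of ker χ, a contradiction. ∎

*Proof of Proposition 7.* We use induction on m. The case m = 1 is trivial. Restrict to the union of 𝒞, and split every vertex into an arc of label and weight zero. Now 0/1 circulations are unions of disjoint cycles.

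Suppose that, after switching, more than half of the cycles have all their labels in one proper subgroup. Then induction applies to those cycles, provided ε is small enough. So assume this does not happen.

Let z be a heaviest cycle. We may assume ω(z) = 1. Form D′ by reversing the arcs of z and negating their labels. Call the reversed cycle Z. Its arcs have *loss* ω, and all other arcs have loss zero. It suffices to find a subgraph of D′ of total loss at most ½ in which unions of disjoint cycles attain every residue. Adding one of residue −γ(z) to z then proves the proposition with 𝒞′ = 𝒞.

Set q′ = mq+1, a = 4m²(2^m q′+m), δ = 1/(100m) and η = 2^{−m−2}δ. Choose ε so that ζ := 3(2a+1+m)ε ≤ η/2. For a vertex set P, let μ(P) be the fraction of cycles that meet P. Cutting a path according to such a measure is a familiar device for brambles; see for example [KK].

*Hubs.* Since μ(Z) = 1, we can greedily find 12m consecutive disjoint subpaths of Z, each with μ ≥ δ. Group them into consecutive triples, and keep the m triples of least loss. Their total loss is at most ¼.

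In the middle member of the j-th kept triple, choose a subpath H_j with 2^jη ≤ μ(H_j) ≤ 2^jη + ε. Let P_j and P′_j be the parts of the triple before and after H_j. Write H_{≤j} = H_1 ∪ … ∪ H_j. Then μ(H_{≤m}) ≤ δ/2, and at least an η fraction of the cycles meet H_j but not H_{≤j−1}.

*Cores.* Let H = H_{≤j} and |X| ≤ 2a+1. We claim that some strong component of D′−H−X contains the vertex sets of all the cycles avoiding H, with at most ζ|𝒞| exceptions. We call it the *core*.

Let U be a vertex set that no arc of D′−H−X enters. A cycle that avoids H ∪ X and crosses U must enter U by an arc of z. The reverse of that arc leaves U. Each of the at most 2a+1+m paths of Z−H−X leaves U at most once. So at most ζ|𝒞|/3 such cycles cross U.

Order the strong components topologically, and take the shortest initial union that contains one of the cycles. Since the cycles pairwise intersect, none lies wholly outside it. Apply the crossing bound to this union and to the preceding one, and discard the cycles meeting X. This proves the claim.

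A core contains more than half of the cycles. Hence cores are nested as more vertices are deleted. Also, by our assumption, the residues of the closed walks through any vertex of a core lie in no proper subgroup.

*Links.* Call a subpath P of H_j *in-linked* if the following holds for every X with |X| ≤ a: there is a path from the core of D′−H_{≤j}−X to P that avoids X and meets H_{≤j} only at its end. Define *out-linked* symmetrically.

Since η > ζ, the core of D′−H_{≤j−1}−X meets H_j. So H_j has both properties, even for |X| ≤ 2a+1. Take the shortest initial subpath P of H_j that has one of the properties. Then H_j − P has the other. To see this, add to X the last vertex v of P and a set witnessing that P−v lacks the other property.

Thus H_j splits into an out-linked path H_j⁺ and an in-linked path H_j⁻. Switch so that all arcs of the hubs have label zero.

*A subgraph of small loss.* Fix j and a coset of a proper subgroup. For every X with |X| ≤ a, we can walk from H_j⁺ through the core to H_j⁻, avoiding X, with interior outside H_{≤j} and residue outside the coset. Apply Menger's theorem in the covering digraph on V(D′)×Γ. It gives a such walks (a being the constant above) that together visit each vertex at most m times. Keep the q′ walks of least loss. Their total loss is at most mq′/a, and no q vertices meet them all.

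Similarly, every core of D′−H_{≤m}−X meets every P′_i and every P_j. So D′−H_{≤m} contains at least a disjoint P′_i–P_j paths. For each pair (i,j), keep the m paths of least loss.

Let N_0 be the union of the kept triples, walks and paths. By the choice of a, its loss is at most ½.

*Opening the hubs.* Obtain N_j from N_{j−1} as follows.

- Redirect the arcs entering the first vertex of H_j⁺ to a new sink t_j.
- Let the arcs leaving the last vertex of H_j⁻ start instead at a new source s_j.
- Delete all remaining arcs with head in H_j⁺ or tail in H_j⁻.

Let Σ_j be the set of residues of {s_1,…,s_j}–{t_1,…,t_j} linkages in N_j.

We have Σ_m ≠ ∅. If H_j⁻ precedes H_j⁺, use the arc s_jt_j. The remaining sources can be linked to the remaining sinks by Menger's theorem. Indeed, a set with fewer vertices than there are remaining sources misses some s_iP′_i, some P_jt_j, and one of the m paths between them.

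Apply Lemma 8 in N_j with A = V(H_j⁺) and B = V(H_j⁻). A linkage with one extra source in A and one extra sink in B extends along H_j⁺ and H_j⁻ to a linkage counted by Σ_{j−1}. Hence |Σ_{j−1}| ≥ min(m, |Σ_j|+1). It follows that Σ_0 = Γ. ∎

## 6. Graphic nodes

### 6.1 Setting and algorithm

Let V be the vertex set of the node's digraph. Each block has at most three *terminals*, the ends of its edges in that digraph. Let ∂y_τ ∈ ℤ^V be the net inflow along these edges, and put ∂y = Σ∂y_τ. A block attached along a self-loop is regarded as having pattern zero.

In this section, a *vector* is a point y of the box with y_τ ∈ L_τ for all τ. It lies in L exactly when ∂y = 0.

A move with boundary e_v − e_u is an *arc* u→v. A terminal v is *active* in y_τ if ∂y_τ(v) ≠ 0. By Lemma 5, y_τ is a conformal sum of loops and arcs, with no cancellation among the boundaries of the arcs. Two vectors of the same block with nonzero boundaries have a common active terminal.

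Translate an optimum of the node's linear relaxation to 0, and pass to reduced costs. Then c_e y_e ≥ 0 throughout the box, for every coordinate e. Distinct vectors with equal boundary still have distinct costs.

Let D be the digraph of arcs available at 0. Its costs are nonnegative, and its cheapest arcs can be read from the tables. Break ties between paths by adding generic positive infinitesimals to the arc costs.

Let K = O(1) be sufficiently large. Let 𝓕 be the family of vertex sets obtained from ∅ by at most K operations of the following kind: add to the current set F the shortest path in D−F between two chosen vertices, possibly equal. This family has polynomial size.

A vector *avoids* a vertex set F if it has no active terminal in F. It avoids a set 𝓔 of blocks if it vanishes on them. Its *components* are obtained by joining nonzero blocks that have a common active terminal.

The initial pool 𝒫_0 contains:

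- all table entries;
- for each integral d with ‖d‖₁ ≤ K, each F ∈ 𝓕 and each set 𝓔 of at most K blocks, the cheapest vector with boundary d that avoids F and 𝓔;
- all components of those vectors.

These cheapest vectors are found by linear programming. Indeed, the elements of L avoiding F and 𝓔 form a regular lattice, since decomposing into cycles of arcs uses only active terminals.

A *state* is a tuple (F, 𝓔, A, d, σ). Here F ∈ 𝓕, the set 𝓔 is the block support of a sum of at most K members of 𝒫_0, the set A has at most K vertices, d is integral and supported in A with ‖d‖₁ ≤ K, and σ ∈ Γ. A vector *matches* the state if it avoids F and 𝓔, has boundary d and residue σ, and each of its components has an active terminal in A.

**Algorithm.** For i = 1, …, |V|, form 𝒫_i by adding to 𝒫_{i−1}, for every state, the cheapest matching signed sum of at most K members of 𝒫_{i−1}. Return the cheapest solution among the signed sums of at most K members of the last pool.

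There are polynomially many states, so the algorithm takes polynomial time. The rest of this section shows that it returns Y. The objects constructed below are used only in the analysis.

### 6.2 Coordinates adapted to Y

Decompose Y into loops and simple cycles of arcs. Call these cycles *strands*. There are fewer than m loops and strands in total, since otherwise a zero-sum subfamily could be removed. Reserve also the blocks containing these loops. In every unreserved block, Y_τ is now a sum of strand arcs.

Let X_0 be the set of terminals of reserved blocks. Let R be the digraph on V∖X_0 of all arcs available at Y. It includes the reversed strand arcs. In a union of disjoint cycles of R, each block has zero or unit pattern. So Lemma 6 gives:

(∗) Disjoint cycles of R with total residue zero have nonnegative total cost. In particular, R does not contain m disjoint negative cycles.

We also need the following observation.

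(†) Let g be an arc of D in an unreserved block with Y_τ ≠ 0. If the head of g is inactive in Y_τ, then some arc available at Y has the same head, an active tail, and cost at most c(g). The symmetric statement holds for tails.

To see this, take the appropriate arc g′ in a conformal decomposition of g − Y_τ. Then Y_τ + g′ lies coordinatewise between Y_τ and g, so it costs at most c(Y_τ) + c(g).

Write c⁺ and c⁻ for the positive and negative parts of the arc costs. Put n = ⌈2/ε⌉ and Λ = 2n², and let h = O(1) be large. A subpath I of a strand in V∖X_0 is *heavy* if R has h cycles C, possibly repeated, that are pairwise disjoint outside I and each satisfy c⁻(C) > Λc⁺(C).

**Lemma 9.** No strand has h disjoint heavy subpaths.

*Proof.* Otherwise we have h groups of h negative cycles. By (∗) and Ramsey's theorem, in its ordinary and bipartite forms, we can select n groups and n cycles from each so that all selected cycles pairwise intersect. Each vertex lies on at most 2n of these n² cycles.

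Apply Proposition 7 with ω = c⁻, and let w be the largest weight in 𝒞′. The resulting disjoint cycles have residue zero, c⁻ ≥ w/2 and c⁺ < n²w/Λ = w/2. This contradicts (∗). ∎

So deleting X_0 and O(1) further vertices cuts the strands into non-heavy paths I_1, …, I_κ, where κ = O(1). Let X consist of the deleted vertices and all terminals of blocks of Y that are active at X_0. We assume κ ≥ 1, since otherwise Y is a sum of O(1) table entries.

**Lemma 10.** For each i there is a function π_i: V∖X_0 → ℝ with the following properties.

1. Along each arc of I_i, π_i increases by at least the cost of the arc.
2. For every t, only O(1) strand arcs join {π_i ≤ t} and {π_i > t}.
3. There are sets W_t of O(1) vertices, for t ∈ ℝ, such that for each arc g: u→v of D−X, the set {t ∈ [π_i(u), π_i(v)) : u ∉ W_t} has measure at most Λc(g).

*Proof.* Consider circulations in R with vertex capacity h on I_i and 1 elsewhere. Reversed arcs of I_i keep their costs, and every other arc costs Λc⁺. Take an optimal integral circulation that is a sum of negative cycles. Since I_i is not heavy, there are fewer than h cycles. In particular, no vertex of I_i is saturated.

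Duality gives entry and exit potentials π(v) and π⁺(v) such that:

- π(v) − π⁺(u) is at most the modified cost of each arc u→v, with equality on used arcs;
- π⁺ ≤ π at unsaturated vertices, and π⁺ ≥ π at used vertices.

Take π_i = π. Property 1 follows.

Let U_t = {v : π(v) ≤ t < π⁺(v)}. Its vertices are saturated. Along a used cycle, the potential falls only on reversed arcs of I_i, and at most one of these crosses level t. So each used cycle contains at most one vertex of U_t, and |U_t| < h.

A strand arc that crosses level t downwards has its head in U_t, because its reverse has c⁺ = 0. Upward and downward crossings alternate along a path. This proves property 2.

Let W_t consist of U_t and the terminals of all blocks of Y that are active at U_t or contain a strand arc crossing level t. Consider g: u→v in a block τ, and a level t counted in property 3.

If Y_τ = 0, then g is an arc of R. So t lies in [π⁺(u), π(v)), an interval of length at most Λc(g).

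Otherwise, the active terminals of Y_τ lie outside U_t and on one side of t. If they lie on the lower side, then v is inactive. By (†), R has an arc u′→v with u′ active and cost at most c(g), and t ∈ [π⁺(u′), π(v)). If they lie on the upper side, then u is inactive, and we use an arc u→v′ from (†) in the same way. At most one terminal is inactive, so only one of these cases occurs for a given g. ∎

Put π = (π_1, …, π_κ), and give ℝ^κ the maximum norm. *Rectangles* and *cubes* are products of intervals (α,β]. For a rectangle Q, we use the following notation:

- Q^{+s} is Q enlarged by s on every side;
- V(Q) = {v ∉ X : π(v) ∈ Q};
- Y[Q] is the restriction of Y to the unreserved blocks whose active terminals all lie in V(Q).

By Lemma 10(2), the strands meet V(Q) in at most k = O(1) subpaths, where k is independent of Q. So Y[Q] has a boundary of size O(1). By Lemma 10(1), if Q is a cube of side s, then c(Y[Q]) ≤ κs.

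**Lemma 11 (barriers).** For every cube Q and every s > 0, there is F ∈ 𝓕 with X ⊆ F and |F ∩ V(Q)| = O(1) such that the following holds. Every walk of D−F with both ends in V(Q) and cost at most s/(2Λ) stays in V(Q^{+s}).

*Proof.* Outside each facet of Q there is a slab α < π_i < α+s. A *crossing* is a path of cost at most s/(2Λ) from {π_i ≤ α} to {π_i ≥ α+s}. A walk as in the statement that leaves Q^{+s} contains a crossing of one of these slabs.

By Lemma 10(3), a crossing meets W_t for at least half of the levels t of its slab. So a slab has only O(1) disjoint crossings.

Start with F = X. For each slab, add a shortest crossing of D−F to F as long as one exists. Such a crossing is the shortest path between its ends. Its interior lies in the slab, and hence outside V(Q). ∎

### 6.3 Away from negative cycles

Scan the negative cycles of R by increasing π-diameter, choosing each one that is disjoint from those already chosen. By (∗), fewer than m are chosen. Let Ξ contain the image of one vertex from each chosen cycle. If none was chosen, let Ξ be an arbitrary single point. Every negative cycle has a vertex whose distance from Ξ is at most the diameter of that cycle.

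Put b = 2Λκk and λ = 1 + 2(k+1)b. A cube of side s is *clear* if its distance from Ξ exceeds 2λs.

**Lemma 12.** If a rectangle Q\* lies in a clear cube Q, then Y[Q\*] is a sum of O(1) members of 𝒫_0.

*Proof.* Let s be the side of Q. Put Q_j = Q^{+jbs} and W = V(Q_{k+1}). Then R[W] has no negative cycle. So there is p: W → ℝ with p(v) − p(u) ≤ c(g) for every arc g: u→v of R[W]. In particular, along a strand arc in W, p increases by at least the cost of the arc.

Tile Q_{k+1} by cubes of side s, and refine the tiling by the facets of Q\*. The tiles cut the strands into O(1) subpaths. The values of p at the ends of these subpaths partition ℝ into O(1) *cells*, which are points and open intervals.

Call a block *exceptional* if it has a strand arc that joins W to its complement, or joins different tiles, or joins different cells. Since p is monotone along the strands in W, there are O(1) exceptional blocks. Their table entries lie in 𝒫_0. Every other block of Y that is active in W has all its active terminals in one tile and one cell. We treat each cell J separately.

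If J is a point, its nonexceptional blocks in Q\* form a vector of cost zero with a boundary of size O(1). This is the cheapest vector with that boundary, so it belongs to 𝒫_0.

Now let J be an open interval. On each of the at most k strand subpaths in W, the vertices with p ∈ J lie in one tile. So some shell Q_{j+1}∖Q_j contains no such vertex. Take F from Lemma 11 for the cube Q_j and width bs.

Let 𝓔 consist of the exceptional blocks and the blocks of Y active at F ∩ V(Q_j). Let S consist of the remaining blocks of Y in Q_j with cell J. They lie in at most k tiles, so c(Y_S) ≤ kκs = bs/(2Λ).

Let y be the cheapest vector with boundary ∂Y_S that avoids F and 𝓔. We show that y = Y_S. This suffices, because the part of Y_S in Q\* consists of O(1) components.

The vector y decomposes into paths of D−F with ends in V(Q_j), since any cycle or loop could be removed. By Lemma 11, its active terminals lie in V(Q_{j+1}).

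Let p̄ be p truncated to the closure of J, and put val(y_τ) = c(y_τ) − ⟨p̄, ∂y_τ⟩. It is enough to prove val(y_τ) ≥ val((Y_S)_τ) for every τ. Summing then gives c(y) ≥ c(Y_S).

*Case 1: τ ∉ S.* We show that every arc g: u→v of y_τ satisfies c(g) ≥ p̄(v) − p̄(u). If Y_τ = 0, this holds because g is an arc of R[W] with nonnegative cost.

Otherwise, Y_τ and y_τ have a common active terminal. Since τ ∉ S ∪ 𝓔, the active terminals of Y_τ lie in a single cell other than J. Suppose this cell is above J; the other case is symmetric. If u is active in Y_τ, then p̄(u) is the maximum value of p̄, and we are done. If not, then v is active, and (†) gives an arc u→v′ of R[W] with p̄(v′) = p̄(v) and cost at most c(g). The inequality follows, since c(g) ≥ 0.

*Case 2: τ ∈ S.* Let w be any vector of this block whose active terminals lie in W. Decomposing w − Y_τ and using Lemma 6 for the loops gives

c(w) − ⟨p, ∂w⟩ ≥ c(Y_τ) − ⟨p, ∂Y_τ⟩ = val(Y_τ).

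Among the active terminals of y_τ, the functions p and p̄ can differ only at a terminal v that is inactive in Y_τ. If there is no such v, or if (p(v) − p̄(v))·∂y_τ(v) ≥ 0, take w = y_τ.

Otherwise, the arcs of y_τ at v either leave a maximum of p̄ or enter a minimum of p̄. So they have nonnegative val. Delete them, and take the remainder as w. ∎

### 6.4 Near negative cycles

Put B = 4Λκ + 2. A cube with centre x ∈ Ξ and radius r is *good* if no point of Ξ has distance from x in (r/2, Br].

**Lemma 13.** If Q is good, then 𝒫_{|V(Q)|} contains a vector obtained from Y[Q] by deleting O(1) blocks.

*Proof.* We use induction on |V(Q)|. If π is constant on V(Q), then Y[Q] has cost zero and belongs to 𝒫_0. So assume π is not constant there.

There are at most m² distances between points of Ξ. Hence, for some r′ = r/(4(2B)^i) with 0 ≤ i ≤ m², none of them lies in (r′/2, Br′]. The points of Ξ in Q then form clusters of diameter at most r′/2. Centre a cube of radius r′ at one point of each cluster. These *subcubes* are good, disjoint and contained in Q.

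If a subcube contains all of V(Q), replace Q by it. This does not change Y[Q], and it can happen only finitely often. So we may assume that induction applies to every subcube.

Let s = 4Λκr. The part of Q^{+s} outside the subcubes has distance at least r′/2 from Ξ, and r/r′ = O(1). It can therefore be partitioned into O(1) rectangles, each contained in a clear cube and lying either inside or outside Q. Lemma 12 applies to all of them.

Take F from Lemma 11 for Q and s. Let S be the set of blocks of Y[Q] that avoid F. It omits only O(1) blocks of Y[Q], and this bound does not depend on the induction. By induction, Lemma 12 and Lemma 10(2), the vector Y_S is a signed sum of O(1) members of 𝒫_{|V(Q)|−1}.

Let 𝓔 consist of the blocks of Y outside S that have an active terminal in V(Q^{+s}). By Lemma 12, 𝓔 is the block support of a sum of O(1) members of 𝒫_0. Let A be the set of ends of the O(1) strand subpaths that form Y_S. Then Y_S matches the state (F, 𝓔, A, ∂Y_S, γ(Y_S)).

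Suppose a cheaper vector y also matches this state. After identifying the vertices of A, the arcs of y form a connected Eulerian digraph. So each active terminal of y lies on a walk from A to A in D−F of cost at most c(y) ≤ 2κr = s/(2Λ). By Lemma 11, all these terminals lie in V(Q^{+s}).

A block used by both y and Y − Y_S would have a common active terminal there, and so would belong to 𝓔. Hence there is no such block. But then Y − Y_S + y is a cheaper solution than Y, a contradiction.

So Y_S is the cheapest vector matching the state, and the algorithm adds it to the pool. ∎

A sufficiently large cube centred in Ξ is good and contains π(V∖X). By Lemma 13, Y is the sum of one member of the last pool and O(1) table entries. The algorithm therefore returns Y.

We have now computed the tables at all three types of node in polynomial time. This proves Theorem 2, and hence Theorem 1. ∎
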